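# Semisimplicity of big quantum K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the non-equivariant big quantum K-theory ring of a smooth projective variety is generically semisimple whenever a torus acts on the variety with finitely many fixed points. This includes all flag varieties G/P. The proof identifies the ring with big quantum cohomology by a formal change of coordinates, and removes the equivariant parameter by means of a derivation.

## 1. Introduction

The quantum K-theory of a smooth complex projective variety $X$ was constructed by Givental and Lee [G1, L]. Its big version $QK(X)$ is a commutative deformation of $K^0(X)\otimes\mathbb C$, depending on Novikov variables $Q$ and on a formal class $t$. Its structure constants are built from Euler characteristics on spaces of stable maps. These receive contributions from multiple covers and obey no dimension axiom.

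For the big quantum cohomology $QH(X)$, generic semisimplicity has been studied at length. It is the subject of Dubrovin's conjecture [D] and the hypothesis of Teleman's reconstruction theorem [T]. It was proved for toric varieties by Iritani [I1], for coadjoint varieties by Perrin and Smirnov [PS], and recently for all flag varieties by Li, Liu, Yu and Zhang [LLYZ]. The small quantum cohomology of a flag variety need not be semisimple [CP].

This paper treats the same question in K-theory, where I know of no result of comparable generality. If a torus acts with finitely many fixed points, localization makes the equivariant rings semisimple. The difficulty is that their idempotents can have poles where the equivariant parameter vanishes.

**Conventions.**

1. K-theory is topological. K-theory and cohomology have complex coefficients and are taken in even degree.
2. Curve classes are taken modulo torsion, so the Novikov ring $\mathbb C[[Q]]$ is a domain.
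3. Let $E$ be a commutative algebra, free of finite rank over a domain $B\supset\mathbb Q$. We call $E$ *generically semisimple* if $E\otimes_B\operatorname{Frac}B$ is a product of fields. Equivalently, $E$ is reduced. Equivalently again, the discriminant $\det(\operatorname{Tr}(e_ae_b))$ of a basis $\{e_a\}$ is nonzero.

**Notation.** Put $H=H^{\mathrm{even}}(X)$, with a homogeneous basis $\phi_0=1,\dots,\phi_N$ and coordinates $\tau=\sum\tau^a\phi_a$. Fix a basis $\Phi_0=1,\dots,\Phi_N$ of $K^0(X)$, with coordinates $t=\sum t^a\Phi_a$. Let $\mathfrak m\subset\mathbb C[[Q,t]]$ be the ideal of series without constant term.

### 1.1. Statement of the results

**Theorem 1.** *Let $X$ be a smooth projective variety on which an algebraic torus acts with finitely many fixed points. Then the non-equivariant ring $QK(X)$ is generically semisimple.*

The proof has two parts. The first needs no group action.

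**Theorem 2 (Quantum Chern character).** *Let $X$ be any smooth projective variety. There are a class $\tau_0\in H^{\ge4}(X)$ and a series $\tau(t,Q)\in\tau_0+H\otimes\mathfrak m$ such that*
$$\Phi_a\longmapsto \frac{\partial\tau}{\partial t^a}$$
*is an isomorphism of $\mathbb C[[Q,t]]$-algebras from $QK(X)$ to the quantum cohomology at $\tau(t,Q)$. Modulo $\mathfrak m$ it is the Chern character.*

*Remark.* The geometric input for Theorem 2 is the quantum Hirzebruch–Riemann–Roch theorem of Givental and Tonita [GT]. We extract its consequence for the ring structure.

The second part concerns the big equivariant quantum cohomology $QH_T(X)$, where $T=\mathbb C^*$ and $H_T^*(pt)=\mathbb C[\lambda]$.

**Main Lemma.** *For any action of $T$ on $X$, the ring $QH_T(X)$ has a $\mathbb C$-linear derivation $D$ such that $D(\lambda)$ divides a Novikov monomial.*

Thus the spectrum of $QH_T(X)$ carries a vector field transverse to $\lambda=0$, and this prevents that fibre from acquiring nilpotents. The two parts give the following criterion, from which Theorem 1 follows.

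**Corollary.** *For any action of $T$ on $X$, if one of the rings $QK(X)$, $QH(X)$, $QH_T(X)$ is generically semisimple, then all three are.*

## 2. Preliminaries

### 2.1. Quantum cohomology

The product on $QH(X)=H\otimes\mathbb C[[Q,\tau]]$ is defined by
$$\int_X(\phi_a\star_\tau\phi_b)\,\phi_c=\sum_{d,n}\frac{Q^d}{n!}\langle\phi_a,\phi_b,\phi_c,\tau,\dots,\tau\rangle_{0,n+3,d}.$$

Let $\tau'$ denote the coordinates on $H^0\oplus H^2$, and $\tau''$ those on $H^{\ge4}$. By the dimension axiom, the structure constants lie in
$$B_0=\mathbb C[\tau''][[Q,\tau']].$$
They can therefore be expanded at any $\tau_0\in H^{\ge 4}$. The expansion map $B_0\to\mathbb C[[Q,\tau-\tau_0]]$ is injective.

Let $\{\phi^b\}$ be the Poincaré dual basis, and put
$$M(\tau)\alpha=\alpha+\sum_{b,d,n}\frac{Q^d}{n!}\Big\langle\alpha,\tau,\dots,\tau,\frac{\phi_b}{-z-\psi}\Big\rangle_{0,n+2,d}\phi^b,$$
where unstable terms are omitted. This operator can also be expanded at $\tau_0$. It is invertible, it equals $e^{-\tau/z}$ at $Q=0$, and it satisfies
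$$-z\,\frac{\partial M}{\partial\tau^a}=M\circ(\phi_a\star_\tau).\tag{1}$$
Givental's cone is the union of the spaces $zM(\tau)H[[z]]$, with coefficients in the ground ring [G2].

### 2.2. Equivariant quantum cohomology and shift operators

Suppose that $T$ acts on $X$. Lift the $\phi_a$ to a homogeneous $\mathbb C[\lambda]$-basis of $H_T^{\mathrm{even}}(X)$, and set
$$A=\mathbb C[\lambda][[Q,\tau]],\qquad A_z=\mathbb C[\lambda,z][[Q,\tau]].$$
Equivariant Gromov–Witten invariants define a product $\star$ on
$$\mathcal H=QH_T(X)=\bigoplus_a A\phi_a,$$
and $\mathcal H/\lambda\mathcal H=QH(X)$. The operators
$$\nabla_a=z\frac{\partial}{\partial\tau^a}+\phi_a\star$$
on $\mathcal H_z=\bigoplus_a A_z\phi_a$ commute with one another.

Shift operators go back to Seidel [S], Okounkov–Pandharipande [OP] and Braverman–Maulik–Okounkov [BMO]. We use Iritani's version for big quantum cohomology.

**Proposition 2.1** ([I2, §3]). *There are $\mathbb C[z][[Q,\tau]]$-linear operators $\mathbb S_+$ and $\mathbb S_-$ on $\mathcal H_z$ such that:*

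- (a) $\mathbb S_\pm\circ f(\lambda)=f(\lambda\mp z)\circ\mathbb S_\pm$ *for $f\in A_z$;*
- (b) $[\mathbb S_\pm,\nabla_a]=0$ *for every $a$;*
- (c) $\mathbb S_+\mathbb S_-=Q^e$ *for some curve class $e$.*

### 2.3. Quantum K-theory

Write $\langle\cdots\rangle^K$ for Euler characteristics against the virtual structure sheaf, and put $\partial_a=\partial/\partial t^a$. Define
$$\mathcal F=\sum_{d,n}\frac{Q^d}{n!}\langle t,\dots,t\rangle^K_{0,n,d},\qquad G_{ab}=\partial_0\partial_a\partial_b\mathcal F.$$
The product $\Phi_a\bullet\Phi_b=\sum_c N_{ab}^c\Phi_c$ on $QK(X)=K^0(X)\otimes\mathbb C[[Q,t]]$ is determined by
$$\sum_cN_{ab}^cG_{ce}=\partial_a\partial_b\partial_e\mathcal F.$$

Let $\{\Phi^b\}$ be the dual basis for the pairing $\chi(E\otimes F)$, and let $L$ be the cotangent line at the first marked point. The $J$-function
$$J=1-q+t+\sum_{b,d,n}\frac{Q^d}{n!}\Big\langle\frac{\Phi_b}{1-qL},t,\dots,t\Big\rangle^K_{0,n+1,d}\Phi^b$$
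is a series in $Q$ and $t$ whose coefficients are rational in $q$. By [G1, L] it satisfies
$$(1-q)\,\partial_a\partial_bJ=\sum_cN_{ab}^c\,\partial_cJ.\tag{2}$$

Givental and Tonita show that the Laurent expansion of $J$ at $q=1$ lies on the cone of fake quantum K-theory. By a theorem of Coates and Givental [CG], the Chern character and the substitution $q=e^z$ identify that cone with the cohomological cone multiplied by a characteristic class. We need only the following form of these results.

**Proposition 2.2** ([GT, CG]). *There are $\tau_0\in H^{\ge4}$ and an invertible $\gamma\in H[[z]]$, both independent of $Q$ and $t$, such that*
$$I=e^{-\tau_0/z}\,\gamma\,\operatorname{ch}(J)\big|_{q=e^z}$$
*lies on Givental's cone. That is,*
$$I=-z\,M(\tau)\,u\tag{3}$$
*for some $\tau\in\tau_0+H\otimes\mathfrak m$ and $u\in H[[z]][[Q,t]]$.*

Here $e^{-\tau_0/z}\gamma$ is $\sqrt{\operatorname{td}X}$ times the inverse of the class $\triangle$ of [GT]. The polar part of $\log\triangle$ is $z^{-1}$ times a linear combination of the classes $\operatorname{ch}_l(TX)$ with $l\ge2$, which accounts for $\tau_0$.

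## 3. Proof of the Main Lemma

The construction uses the principle that relations in quantum cohomology are closed under Poisson bracket [GK, HMT]. We apply it to the relation that expresses the shift operator through the $\nabla_a$.

Let $\mathcal D$ be the algebra of operators on $\mathcal H_z$ generated by $A_z$, the $\nabla_a$ and $\mathbb S_\pm$. All its elements are $\mathbb C[z]$-linear.

**Lemma 3.1.** *We have $[\mathcal D,\mathcal D]\subset z\mathcal D$. Each $U\in\mathcal D$ acts on $\mathcal H_z/z\mathcal H_z=\mathcal H$ as quantum multiplication by an element $\sigma(U)$. The map $\sigma:\mathcal D\to\mathcal H$ is a surjective ring homomorphism.*

*Proof.* For $f\in A_z$,
$$[\nabla_a,f]=z\frac{\partial f}{\partial\tau^a},\qquad [\mathbb S_\pm,f]=\big(f(\lambda\mp z)-f(\lambda)\big)\mathbb S_\pm ,$$
and both lie in $z\mathcal D$. The $\nabla_a$ commute with one another and with $\mathbb S_\pm$.

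By (a) and (c), the semilinear operators $\mathbb S_+$ and $Q^{-e}\mathbb S_-$ are mutually inverse on the finite free module $\mathcal H_z[Q^{-e}]$. Hence $\mathbb S_+$ and $\mathbb S_-$ commute as well. This proves the first assertion.

It follows that the reduction of $U$ modulo $z$ commutes with $A$ and with every $\phi_a\star$. It is therefore $\mathcal H$-linear, so it is multiplication by its value at $1$. Surjectivity follows from $\sigma(\sum f^a\nabla_a)=\sum f^a\phi_a$ for $f^a\in A$. ∎

*Proof of the Main Lemma.* Write
$$S=\sigma(\mathbb S_+)=\sum_aS^a\phi_a,\qquad S^a\in A.$$
By (c), we have $S\star\sigma(\mathbb S_-)=Q^e$. Put
$$P=\sum_aS^a\nabla_a-\mathbb S_+,$$
so that $\sigma(P)=0$. The module $\mathcal H_z$ has no $z$-torsion. By Lemma 3.1, the formula
$$\delta(U)=z^{-1}[P,U]$$
therefore defines a derivation of $\mathcal D$.

We claim that $\delta$ preserves $\ker\sigma$. Suppose $\sigma(U)=0$. Then both $U$ and $P$ map $\mathcal H_z$ into $z\mathcal H_z$. Thus $U=zU'$ and $P=zP'$ for $\mathbb C[z]$-linear operators $U'$ and $P'$ on $\mathcal H_z$, which need not belong to $\mathcal D$. Consequently
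$$\delta(U)=z[P',U']$$
maps $\mathcal H_z$ into $z\mathcal H_z$. This proves the claim.

Hence $\delta$ descends to a derivation $D$ of $\mathcal H=\mathcal D/\ker\sigma$. The operators $S^a\nabla_a$ commute with $\lambda$, while $[\mathbb S_+,\lambda]=-z\mathbb S_+$. So $D(\lambda)=S$, which divides $Q^e$. ∎

## 4. Removing the equivariant parameter

**Proposition 4.1.** *The ring $QH(X)$ is generically semisimple if and only if $QH_T(X)$ is.*

*Proof.* Let
$$\mathfrak d=\det\big(\operatorname{Tr}(\phi_a\star\phi_b)\big)\in A$$
be the equivariant discriminant. The discriminant of $QH(X)$ is $\mathfrak d|_{\lambda=0}$, so the forward implication is immediate.

Conversely, assume $\mathfrak d\ne0$. Put $\mathcal R=\mathcal H[Q^{-e}]$. By the Main Lemma, $\vartheta=S^{-1}D$ is a derivation of $\mathcal R$ with $\vartheta(\lambda)=1$. We will show that $\mathcal R/\lambda\mathcal R=QH(X)[Q^{-e}]$ is reduced.

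As in Zariski's lemma on derivations, define for $m\ge1$
$$\pi_m(x)=\sum_{k=0}^{2m-1}\frac{(-\lambda)^k}{k!}\,\vartheta^k(x).$$
By the Leibniz rule, $\pi_m$ induces a ring homomorphism $\mathcal R\to\mathcal R/\lambda^{2m}\mathcal R$. Moreover,
$$\pi_m(\lambda)=0,\qquad \pi_m(x)\equiv x\pmod\lambda .$$

Suppose that $x^2\in\lambda\mathcal R$ and $x\notin\lambda\mathcal R$. Then $y=\pi_m(x)$ satisfies
$$y^2\in\lambda^{2m}\mathcal R,\qquad y\notin\lambda\mathcal R.$$
Let $F=\operatorname{Frac}\mathbb C[[Q,\tau]]$, and extend scalars along the inclusion $A[Q^{-e}]\subset F[[\lambda]]$. Write $y=\sum y^a\phi_a$. At least one $y^a$ is a unit of $F[[\lambda]]$.

For each $b$, multiplication by the square of $\lambda^{-m}y\star\phi_b$ has a matrix with entries in $F[[\lambda]]$. The eigenvalues of $\lambda^{-m}y\star\phi_b$ are therefore integral over $F[[\lambda]]$, and so is their sum. Hence
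$$\sum_ay^a\operatorname{Tr}(\phi_a\star\phi_b)\in\lambda^mF[[\lambda]]\qquad\text{for all }b.$$
By Cramer's rule, $\lambda^m$ divides $\mathfrak d\,y^a$ for every $a$, and so it divides $\mathfrak d$. Since $m$ is arbitrary, $\mathfrak d=0$, a contradiction. ∎

## 5. The quantum Chern character

*Proof of Theorem 2.* Take $I$, $\tau$ and $u$ from Proposition 2.2. Write $\star$ for the non-equivariant product at $\tau=\tau(t,Q)$. Differentiating (3) and using (1) gives
$$\partial_aI=M(\tau)v_a,\qquad v_a=(\partial_a\tau)\star u-z\,\partial_au.\tag{4}$$
In particular, $v_a$ has no pole at $z=0$.

*Step 1: the classical limit.* Set $Q=t=0$. Then $J=1-q$, $\partial_aJ=\Phi_a$ and $M(\tau)=e^{-\tau_0/z}$, and $\star$ is the cup product. Equations (3) and (4) become
$$u=\gamma\,\frac{e^z-1}{z},\qquad v_a=\gamma\operatorname{ch}\Phi_a .$$

Thus $u_0=u|_{z=0}$ is congruent to $\gamma(0)$ modulo $\mathfrak m$, and so it is invertible for $\star$. Setting $z=0$ in (4) now gives
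$$\partial_a\tau\equiv\operatorname{ch}\Phi_a\pmod{\mathfrak m}.\tag{5}$$
Therefore $\Phi_a\mapsto\partial_a\tau$ is an isomorphism of modules.

*Step 2: multiplicativity.* The passage from $J$ to $I$ is linear and independent of $Q$ and $t$. Hence (2) implies
$$(1-e^z)\,\partial_a\partial_bI=\sum_cN_{ab}^c\,\partial_cI.$$
Substitute (4), apply (1) again, and cancel $M(\tau)$. This yields
$$\frac{e^z-1}{z}\Big((\partial_a\tau)\star v_b-z\,\partial_av_b\Big)=\sum_cN_{ab}^c\,v_c.$$
At $z=0$ this reads
$$(\partial_a\tau)\star(\partial_b\tau)\star u_0=\sum_cN_{ab}^c\,(\partial_c\tau)\star u_0.$$
Cancelling $u_0$ shows that the map is multiplicative. Being bijective, it also preserves the unit. ∎

*Proof of the Corollary.* By (5) and the formal inverse function theorem, substitution of $\tau(t,Q)$ is an isomorphism
$$\mathbb C[[Q,\tau-\tau_0]]\longrightarrow\mathbb C[[Q,t]].$$
Its restriction to $B_0$ is therefore injective.

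By Theorem 2, this substitution carries the discriminant of $QH(X)$ to that of $QK(X)$, up to the square of the invertible Jacobian determinant. So one discriminant vanishes exactly when the other does. Proposition 4.1 supplies the remaining equivalence. ∎

*Proof of Theorem 1.* A general one-parameter subgroup $T$ of the given torus has the same finite fixed locus. At $Q=\tau=0$, the ring $QH_T(X)$ is $H_T^*(X)$. By the localization theorem,
$$H_T^*(X)\otimes_{\mathbb C[\lambda]}\mathbb C(\lambda)\cong\prod_{p\in X^T}\mathbb C(\lambda).$$
Thus $\mathfrak d|_{Q=\tau=0}\neq0$, so $QH_T(X)$ is generically semisimple. The Corollary finishes the proof. ∎

## 6. Examples and final remarks

### 6.1. The derivation for the projective line

With suitable choices of the action and of the lift $p$ of the point class, $QH_T(\mathbb P^1)$ has the relation
$$p(p+\lambda)=Qe^{\tau^1}.$$
Here $S=p+\lambda$, and
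$$D(p)=0,\qquad D(\lambda)=p+\lambda,\qquad D(\tau^0)=\lambda,\qquad D(\tau^1)=1 .$$
The derivation sends each side of the relation to itself. It moves the parameters $\tau$, which is why the argument requires the big ring.

### 6.2. Final remarks

1. *Varieties covered.* Theorem 1 applies to all $G/P$ and to smooth projective toric and spherical varieties. It also applies to Bott–Samelson varieties and to Hilbert schemes of points on smooth projective toric surfaces. No Fano hypothesis is needed, and line bundles need not generate $K^0(X)$. For toric varieties and for $G/P$, Sections 3 and 4 can be replaced by [I1] and [LLYZ] respectively.

2. *A necessary condition.* The Corollary, applied to the trivial action, shows that $QK(X)$ and $QH(X)$ are generically semisimple for exactly the same varieties. By [HMT], generic semisimplicity of $QK(X)$ therefore forces $h^{p,q}(X)=0$ for $p\ne q$.

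3. *Limits of the result.* The statements concern formal power series at the generic point. They do not assert convergence, or semisimplicity of the small ring at $t=0$. Theorem 2 identifies the small ring with quantum cohomology at $\tau(0,Q)$, which need not lie in $H^2$.
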